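# Limit sets and growth of conjugacy classes of higher rank locally symmetric spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X$ be an irreducible symmetric space of noncompact type and $\Gamma$ a Zariski dense discrete group of isometries whose limit set is not the whole Furstenberg boundary. We show that the number of free homotopy classes of closed geodesics meeting a bounded set grows at the rate of the critical exponent. We also show that their growth in any prescribed direction of the Weyl chamber is given by Quint's growth indicator. For these groups this answers a question of Chow and Oh. No regularity, transversality or finiteness assumption is made, and the results extend to reducible $X$.

## 1 Introduction

Let $X$ be a Hadamard manifold, $o\in X$, and $\Gamma$ a discrete group of isometries of $X$. Put $N_\Gamma(t):=\#\{\gamma\in\Gamma\mid d(o,\gamma o)\le t\}$, and let $\delta(\Gamma)$ be the critical exponent. For a bounded open set $W\subset X$, let $P(t;W)$ be the number of conjugacy classes which contain an axial isometry of translation length $\le t$ with an axis meeting $W$. If $\Gamma$ is torsion free, these classes are free homotopy classes of closed geodesics in $X/\Gamma$. We ask whether they grow as fast as the orbit.

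For compact manifolds this is due to Margulis [M] in negative curvature and to Knieper [K] in geometric rank one. Link [L1] removed the compactness assumption. She proved that $\frac1t\log P(t;W)\to\delta(\Gamma)$ for large $W$, provided $\Gamma$ is nonelementary and contains an axial isometry whose axis bounds no flat half plane.

In a symmetric space of higher rank no such isometry exists. A regular closed geodesic lies in an immersed maximal flat, and the returns of this flat to $W$ account for the orbit points which belong to the same conjugacy class. A priori there may be exponentially many of them.

The question has been settled for groups with a rank one structure built into their definition. These include Schottky groups [L2], Anosov groups ([S], [CF], [CO]), and relatively Anosov groups and transverse groups with a finite Bowen–Margulis–Sullivan measure [BCZZ]. In these cases more precise asymptotics are known, in part for lengths given by linear forms. General finitely generated linear groups which are not virtually nilpotent have exponential conjugacy growth [BCLM], but this does not identify the rate. For lattices, compact flats have been counted with their volumes as weights [DL]. Chow and Oh [CO] point out the difficulty of removing such weights. They ask whether the growth indicator of a general Zariski dense discrete group can be recovered by counting Jordan projections in tubes.

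From now on $X$ is a symmetric space of noncompact type, $G=\operatorname{Isom}(X)^\circ$, and $\Gamma\subset G$ is discrete and Zariski dense. Let $\Lambda$ be the limit set of $\Gamma$ in the Furstenberg boundary $\mathcal F$, and let $G_0$ be the product of those simple factors of $G$ which preserve $\Lambda$. Our only assumption is
$$\Gamma\cap G_0=\{\mathrm{id}\}.\tag{$*$}$$

**If $X$ is irreducible, $(*)$ just says that $\Lambda\ne\mathcal F$.** It then holds as soon as $\Gamma$ preserves a nonempty proper closed subset of some flag manifold of $G$. In higher rank this covers all Anosov and transverse groups, all groups with a domain of discontinuity in a flag manifold, and all groups preserving a properly convex domain in projective space. The group may be infinitely generated and may contain singular, parabolic or elliptic elements.

Let $m$ be the number of factors in a finest product decomposition of $\Lambda$ which are not full Furstenberg boundaries (see section 5). For irreducible $X$ we have $m=1$. Let $P_{reg}(t;W)$ be the number of $\Gamma$-orbits of maximal flats which contain a flat $\operatorname{Ax}(\gamma)$ meeting $W$, where $\gamma\in\Gamma$ is regular axial of translation length $\le t$. The usual counts of primitive or geometrically distinct closed geodesics lie between $P_{reg}$ and $P$.

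**Theorem 1.** *Suppose $\Gamma$ satisfies $(*)$, and let $W$ be a bounded open set which meets an axis of some regular axial element of $\Gamma$. Then there exists $b>1$ such that for $t\ge1$*
$$\frac{1}{b\,t^m}\,N_\Gamma(t-b)\le P_{reg}(t;W)\le P(t;W)\le N_\Gamma(t+b).$$
*In particular*
$$\delta(\Gamma)=\lim_{t\to\infty}\frac1t\log P(t;W)=\lim_{t\to\infty}\frac1t\log P_{reg}(t;W).$$

If $m=1$ and $N_\Gamma(t)\asymp e^{\delta(\Gamma)t}$, these are the bounds obtained in [L1] for weakly cocompact groups of rank one.

In higher rank, length is a vector. Let $\mu,\lambda:G\to\mathfrak a^+$ be the Cartan and Jordan projections. For $E\subset\mathfrak a$, let $\tau(E)$ and $\tau_W(E)$ be the exponents of convergence of
$$\sum_{\gamma\in\Gamma,\ \mu(\gamma)\in E}e^{-s\|\mu(\gamma)\|}\qquad\text{and}\qquad\sum_{[\gamma],\ \lambda(\gamma)\in E}e^{-s\|\lambda(\gamma)\|}.$$
The second sum runs over the conjugacy classes containing an axial element with an axis meeting $W$. Some such restriction is necessary, since otherwise there may be infinitely many classes of bounded length.

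For a unit vector $v\in\mathfrak a^+$, Quint's *growth indicator* $\psi_\Gamma(v)$ is the infimum of $\tau(\mathcal C)$ over all open cones $\mathcal C\ni v$. A *tube* of direction $v$ is a set $\mathbb Rv+D$, where $D\subset v^\perp$ is nonempty, open and bounded. The asymptotic cone $\mathcal L$ of $\mu(\Gamma)$ is the *limit cone*.

**Theorem 2.** *Let $\Gamma$ and $W$ be as in Theorem 1, and let $v\in\mathfrak a^+$ be a unit vector. Then*
$$\psi_\Gamma(v)=\inf\{\tau_W(\mathcal C)\mid \mathcal C\ni v\text{ an open cone}\}.$$
*If $v$ lies in the interior of $\mathcal L$, then $\tau_W(T)=\psi_\Gamma(v)$ for every tube $T$ of direction $v$.*

The main step is Theorem 4.1, which provides a substitute for an axis without flat half plane. For irreducible $X$ it says that if $\Lambda\neq\mathcal F$, then flats near a generic one can return only in directions which lie in two opposite pointed cones. To prove it, we classify the subgroups of the Weyl group which can occur as the symmetry group of the set of opposite pairs of limit points.

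The case of the full Weyl group is close to the rigidity theorem for convex cocompact groups of Kleiner–Leeb [KL] and Quint [Q2]. The symmetry group is a topological relative of the generalized Weyl groups of Bader and Furman [BF], and Lemma 3.3 uses the classical projectivities of spherical buildings.

We prove nothing about groups with $\Lambda=\mathcal F$. These include lattices and the groups of Dey and Hurtado [DH].

Section 2 collects facts about regular axial isometries and limit sets. In section 3 we determine the symmetry group, and in section 4 we study returns of flats. Theorems 1 and 2 are proved in sections 5 and 6.

## 2 Axial isometries of symmetric spaces

Let $K$ be the stabilizer of $o$, and let $A=\exp\mathfrak a$, where $Ao$ is a maximal flat. Let $\mathfrak a^+$ be a closed Weyl chamber, $M$ the centralizer of $A$ in $K$, and $N^\pm$ the corresponding horospherical subgroups. Put $B=MAN^+$, so that $\mathcal F=G/B$. The points of $\mathcal F$ are called *chambers*. The Zariski topology on $G$ is the one induced from $\operatorname{Aut}(\mathfrak g)$.

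We denote the Weyl group by $\mathcal W$, its longest element by $w_0$, and the Bruhat order by $\le$. The set $S$ of simple roots is identified with the set of simple reflections, and $\iota(w):=w_0ww_0$.

The Cartan projection is defined by $g\in Ke^{\mu(g)}K$, and $\lambda(g)=\lim\mu(g^n)/n$. We have $d(o,go)=\|\mu(g)\|$ and
$$\|\mu(xgx')-\mu(g)\|\le\|\mu(x)\|+\|\mu(x')\|.\tag{1}$$
In particular, a change of base point alters $\mu$ by a bounded amount. If $g$ is axial, its translation length is $\|\lambda(g)\|$, and (1) gives
$$\|\mu(g)-\lambda(g)\|\le 2\,d(o,y)\quad\text{for every point } y \text{ on an axis of } g.\tag{2}$$

An element $g$ is *regular axial* if $g\in kMe^{\lambda(g)}k^{-1}$ for some $k\in G$, with $\lambda(g)$ in the interior of $\mathfrak a^+$. Its axes fill the flat $\operatorname{Ax}(g)=kAo$. Its *fixed pair* is $(g^+,g^-):=(kB,kw_0B)$.

The set $\mathcal F^{(2)}$ of pairs of opposite chambers is the orbit of $p^0:=(B,w_0B)$, and the stabilizer of $p^0$ is $MA$. For $p=kp^0$ and $w\in\mathcal W$ we put
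$$p_w:=kwB,\qquad p\cdot w:=kwp^0=(p_w,p_{ww_0}).$$
The $p_w$ are the chambers of the flat determined by $p$.

For a chamber $\xi=kB$, let $\mathcal F_w(\xi):=kBwB/B$ be the Schubert cell of chambers in position $w$. The sets $\bigcup_{x\le w}\mathcal F_x(\xi)$ are Zariski closed [BT]. If $g$ is regular axial with fixed pair $p=kp^0$, then
$$g^{-n}\zeta\to p_w\ \text{ for }\zeta\in kN^+wB/B,\qquad g^{n}\zeta\to p_w\ \text{ for }\zeta\in kN^-wB/B.\tag{3}$$

For $x\in N^-Me^yN^+$ we put $a(x):=y$. Fix a metric on $G$. Let $\mathcal N(\varepsilon)$ be the set of products $n^-zn^+$, where $n^\pm\in N^\pm$ are $\varepsilon$-close to the identity and $z\in MA$ satisfies $\alpha(a(z))>1/\varepsilon$ for all $\alpha\in S$. The next lemma is a version of the product estimates of Benoist [B1], [B2].

**Lemma 2.1.** *Let $O$ be a neighborhood of $p^0$ in $\mathcal F^{(2)}$, and let $\eta>0$.*

1. *For small $\varepsilon$, every $g\in\mathcal N(\varepsilon)$ is regular axial with fixed pair in $O$, and $\|\lambda(g)-a(g)\|<\eta$.*
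2. *Let $j\geq1$ and let $\Omega\subset N^-MAN^+$ be compact. For small $\varepsilon$, every product $g=z_0x_1z_1\cdots x_jz_j$ with $x_i\in\Omega$ and $z_i\in MA\cap\mathcal N(\varepsilon)$ is regular axial with fixed pair in $O$, and*
$$\Big\|\lambda(g)-\sum a(z_i)-\sum a(x_i)\Big\|<\eta .$$

*Proof.* In the chart $Y\mapsto e^YB$, $Y\in\mathfrak n^-$, an element $z\in MA$ acts linearly, and its norm tends to $0$ as the numbers $\alpha(a(z))$ tend to $\infty$. So for small $\varepsilon$, every $g\in\mathcal N(\varepsilon)$ maps a prescribed small ball around $B$ into itself as a strict contraction. An element of $G$ which fixes a chamber with contracting derivative is regular axial, and this chamber is $g^+$. The same argument applies to $g^{-1}$ near $w_0B$. Hence $g\in cMe^{\lambda(g)}c^{-1}$ with $c$ close to the identity. By (1), $\mu(g)$ is close to both $\lambda(g)$ and $a(g)$. This proves the first claim.

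For the second, suppose $n^+$ is close to the identity and $x\in\Omega$. Then $n^+x=n_1^-z''n_1^+$ with bounded factors, and $a(z'')$ is close to $a(x)$. For $z,z'\in MA$ we have
$$(n^-zn^+)\,x\,z'=\big(n^-\,zn_1^-z^{-1}\big)\,(zz''z')\,\big(z'^{-1}n_1^+z'\big).$$
By induction on $j$, the product $g$ lies in $\mathcal N(\varepsilon')$ and $a(g)$ is $\varepsilon'$-close to $\sum a(z_i)+\sum a(x_i)$, where $\varepsilon'\to0$ as $\varepsilon\to0$. ∎

We use the following results of Benoist for Zariski dense $\Gamma$ ([B1, 3.6], [B2]).

- The limit set $\Lambda$ is the unique minimal nonempty closed $\Gamma$-invariant subset of $\mathcal F$.
- The fixed pairs of regular axial elements of $\Gamma$ form a dense subset of $\Lambda\times\Lambda$.
- The Jordan projections of these elements generate a dense subgroup of $\mathfrak a$.

We put $\Lambda^{(2)}:=(\Lambda\times\Lambda)\cap\mathcal F^{(2)}$.

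**Lemma 2.2.** *Every nonempty open subset of $\Lambda$ is Zariski dense in $\mathcal F$. Every nonempty open $\Gamma$-invariant subset of $\Lambda^{(2)}$ is dense in $\Lambda\times\Lambda$.*

*Proof.* By minimality, finitely many translates of a nonempty open subset cover $\Lambda$. Since $\Lambda$ is Zariski dense and $\mathcal F$ is irreducible, the first claim follows.

Let $U,V,U',V'\subset\Lambda$ be nonempty open sets. Choose a regular axial $\gamma\in\Gamma$ with $\gamma^+\in U'$ and $\gamma^-\in V$. Choose $\xi\in U$ opposite to $\gamma^-$, and $\zeta\in V'$ opposite to $\gamma^+$. For large $n$, the pair $(\xi,\gamma^{-n}\zeta)$ lies in $U\times V$, and its image under $\gamma^n$ lies in $U'\times V'$. ∎

The following lemma combines the idea of Abels, Margulis and Soifer [AMS] with the passage from $\gamma$ to $h^n\gamma h^n$ used in [L1], which goes back to Knieper.

**Lemma 2.3.** *Suppose $p^0$ is the fixed pair of some $h\in\Gamma$, and let $O$ be a neighborhood of $p^0$. There exist a finite set $\Phi\subset\Gamma$ and $b>0$ with the following property. For every $g\in\Gamma$ there is a regular axial element $\hat g\in\Phi g\Phi$ with fixed pair in $O$ and $\|\lambda(\hat g)-\mu(g)\|\le b$.*

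*Proof.* The set $N^-MAN^+$ is Zariski open. Hence any compact subset of $G$ can be covered by finitely many pieces, each of which is moved into a compact subset of $N^-MAN^+$ by left multiplication with an element of $\Gamma$. The same holds for right multiplication.

Write $g=ke^\mu k'$ with $k,k'\in K$ and $\mu=\mu(g)$. Choose $f'$ from a fixed finite subset of $\Gamma$ such that $k'f'=n_2^-z_2n_2^+$ with bounded factors. Then $gf'=xe^\mu z_2n_2^+$, where $x=ke^\mu n_2^-e^{-\mu}$ is bounded.

Next choose $f$ from a fixed finite set such that $fx=n_1^-z_1n_1^+$ with bounded factors. Then
$$fgf'=n_1^-\,(z_1z_2e^\mu)\,n^+,\qquad n^+=(z_2e^\mu)^{-1}n_1^+(z_2e^\mu)\,n_2^+,$$
and $n^+$ is bounded. Given $\varepsilon$, there is therefore a $j$ independent of $g$ such that $\hat g:=h^jfgf'h^j$ lies in $\mathcal N(\varepsilon)$. Now apply Lemma 2.1. ∎

## 3 The Weyl group of the limit set

We call $\Lambda$ *indecomposable* if it is not a product $\Lambda'\times\Lambda''$ with respect to any nontrivial splitting $G=G'\times G''$. This is automatic if $G$ is simple.

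**In sections 3 and 4 we assume that $\Lambda$ is indecomposable and $\Lambda\ne\mathcal F$.**

For $J\subset S$, let $\mathcal W_J$ be the subgroup generated by $J$, let $w_J$ be its longest element, and put $Q_J=B\mathcal W_JB$. The translates of $Q_J/B\subset\mathcal F$ are the *$J$-residues*.

We will use the *Demazure product* $*$ on $\mathcal W$. It is the associative product for which, given $s\in S$, the element $s*w$ is the longer of $w$ and $sw$, and $w*s$ is the longer of $w$ and $ws$. It has the following standard properties.

- It is monotone in both variables for the Bruhat order, and it is preserved by $\iota$.
- We have $u*v=u'v$ for some $u'\le u$.
- The element $w_J*v$ is the longest element of $\mathcal W_Jv$.
- The element $u*v$ is the maximum of all $x$ with $BxB\subset BuBvB$.

**Definition 3.1.** We put
$$\mathcal V:=\{w\in\mathcal W\mid p_w\in\Lambda\text{ for all }p\in\Lambda^{(2)}\},\qquad \mathcal W_\Gamma:=\{w\in\mathcal W\mid\Lambda^{(2)}\cdot w\subset\Lambda^{(2)}\}.$$
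A pair $p\in\Lambda^{(2)}$ is called *generic* if $p_w\in\Lambda$ only for $w\in\mathcal V$.

The set $\mathcal W_\Gamma$ is a subgroup of $\mathcal W$ which contains $w_0$. Therefore $w_0\mathcal V=\mathcal V$, and
$$\mathcal W_\Gamma=\{w\mid w,\ ww_0\in\mathcal V\}=\mathcal V\cap\iota(\mathcal V).\tag{4}$$
For $w\notin\mathcal V$, the set of $p\in\Lambda^{(2)}$ with $p_w\notin\Lambda$ is nonempty, open and invariant. By Lemma 2.2, the generic pairs thus form an open dense subset of $\Lambda^{(2)}$.

**Lemma 3.2.** *If $v\in\mathcal V$ and $\xi\in\Lambda$, then $\Lambda\cap\mathcal F_v(\xi)$ is Zariski dense in $\mathcal F_v(\xi)$. Both $\mathcal V$ and $\mathcal W_\Gamma$ are closed under the Demazure product.*

*Proof.* The map $\zeta\mapsto(\xi,\zeta)_v$ is a regular map from the open cell $\mathcal F_{w_0}(\xi)$ onto $\mathcal F_v(\xi)$, and it sends limit points to limit points. This proves the first claim.

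Let $u,v\in\mathcal V$, and let $p=(\xi,\zeta)$ be the fixed pair of a regular axial $\gamma\in\Gamma$. Then $p_u\in\Lambda$. The chambers of $\mathcal F_v(p_u)$ which lie in $\mathcal F_{u*v}(\xi)$ form a nonempty Zariski open subset of $\mathcal F_v(p_u)$. By the first claim, one of them belongs to $\Lambda$. Applying $\gamma^{-n}$ to it, we get $p_{u*v}\in\Lambda$ from (3). Such pairs $p$ are dense, so $u*v\in\mathcal V$. The statement for $\mathcal W_\Gamma$ follows from (4). ∎

Components of subsets of $S$ are understood with respect to the Dynkin diagram.

**Lemma 3.3.** *Suppose $w_J\in\mathcal W_\Gamma$, and let $I$ be a component of $J$ which is not a component of $S$. Then $\Lambda$ is a union of $I$-residues.*

*Proof.* Write $Q_J=LU^+$, with Levi subgroup $L\supset MA$ and unipotent radical $U^+$, and let $U^-$ be the opposite unipotent subgroup. The $L$-orbits $R^+$ of $B$ and $R^-$ of $w_0B$ are a $J$-residue and an $\iota(J)$-residue. The group $U^\pm$ acts trivially on $R^\pm$.

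The chambers $B\in R^+$ and $w_Jw_0B\in R^-$ have the same stabilizer $L\cap B$ in $L$. For $r\in L/(L\cap B)$ we write $r^\pm\in R^\pm$ for the corresponding chambers.

*Step 1: If $k\in G$ and both $kR^+$ and $kR^-$ meet $\Lambda$, then*
$$kr^+\in\Lambda\iff kr^-\in\Lambda.\tag{5}$$

The group $\mathcal W_\Gamma$ contains $w_{\iota(J)}$, so the situation is symmetric and it suffices to prove one implication. Suppose $kr^+\in\Lambda$. After multiplying $k$ on the right by an element of $L$, we may assume $r^+=B$.

By Lemma 3.2 with $v=w_{\iota(J)}$, the set $\Lambda\cap kR^-$ is Zariski dense in $kR^-$. It therefore contains a chamber $knw_0B$ with $n\in N^+\cap L$. Thus $p=knp^0$ lies in $\Lambda^{(2)}$. As $w_Jw_0\in\mathcal W_\Gamma$, we obtain $kr^-=knw_Jw_0B=p_{w_Jw_0}\in\Lambda$.

*Step 2: Projectivities.* Every limit point is opposite to some other limit point. After conjugating $\Gamma$, we may therefore assume that $p^0\in\Lambda^{(2)}$, and it is enough to show that the $I$-residue of $B$ lies in $\Lambda$. Put
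$$E^\pm:=\{n\in U^\pm\mid nR^\mp\cap\Lambda\ne\emptyset\}.$$
The natural projection from the Zariski open set $U^\pm R^\mp\subset\mathcal F$ onto $U^\pm$ is regular. So by Lemma 2.2, every neighborhood of the identity in $E^\pm$ is Zariski dense in $U^\pm$.

For $n^\pm\in U^\pm$ near the identity, write
$$(n^+)^{-1}n^-=u^-\,l\,u^+,\qquad u^\pm\in U^\pm,\quad l=l(n^+,n^-)\in L.$$
The map $l$ is rational. Put $k:=n^+u^-$. Then $n^-=klu^+$, so $kR^+=n^-R^+$ and $kR^-=n^+R^-$.

Suppose $n^\pm\in E^\pm$. Then (5) applies successively to $\mathrm{id}$, $n^-$, $k$ and $n^+$. It shows that if one of the chambers
$$r^+,\qquad r^-=n^-r^-,\qquad n^-r^+=k(lr)^+,\qquad k(lr)^-=n^+(lr)^-,\qquad n^+(lr)^+=(lr)^+$$
lies in $\Lambda$, then all of them do. Hence $l(n^+,n^-)$ belongs to the closed subgroup $D\subset L$ which preserves $\Lambda\cap R^+$.

*Step 3: The Lie algebra $\mathfrak d$ of $D$.* Let $\mathfrak l_I$ be the simple ideal of $\mathfrak l$ whose simple roots are $I$. Let $\mathfrak i$ be the ideal of $\mathfrak l$ spanned by the $\mathfrak l$-components $[Y,Z]_{\mathfrak l}$, where $Y\in\mathfrak u^+$ and $Z\in\mathfrak u^-$.

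Some root in $I$ is adjacent to a root in $S\setminus J$, so $[\mathfrak l_I,\mathfrak u^+]\ne0$. The Killing form is invariant and pairs $\mathfrak u^+$ nondegenerately with $\mathfrak u^-$. Therefore $\mathfrak i$ is not orthogonal to $\mathfrak l_I$, and it follows that $\mathfrak l_I\subset\mathfrak i$.

Let $D'\subset L$ be a Zariski closed subgroup which contains $l(n^+,n^-)$ for all $n^\pm\in E^\pm$ near the identity. By Zariski density, $D'$ contains all values of $l$. Since
$$l(e^{tY},e^{tZ})=\exp\big(-t^2[Y,Z]_{\mathfrak l}+O(t^3)\big),$$
the Lie algebra of $D'$ contains $\mathfrak i$, and hence $\mathfrak l_I$.

Taking for $D'$ the normalizer of $\mathfrak d$, we find that $[\mathfrak l_I,\mathfrak d]\subset\mathfrak d\cap\mathfrak l_I$. In particular $\mathfrak d\cap\mathfrak l_I$ is an ideal of $\mathfrak l_I$. Suppose it were zero. Then $D^\circ$ would centralize $\mathfrak l_I$. Elements of $D$ near the identity lie in $D^\circ$, so we could take for $D'$ the centralizer of $\mathfrak l_I$. This would make $\mathfrak l_I$ abelian, which is absurd.

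Hence $\mathfrak l_I\subset\mathfrak d$. The connected subgroup with Lie algebra $\mathfrak l_I$ acts transitively on the $I$-residue of $B$, so this residue lies in $\Lambda$. ∎

Let $\Theta$ be the set of $s\in S$ such that $\Lambda$ is a union of $\{s\}$-residues and also a union of $\{\iota(s)\}$-residues. By (4) we have $\mathcal W_\Theta\subset\mathcal W_\Gamma$.

The set $\Theta$ contains no component of $S$. Otherwise the full Furstenberg boundary of a simple factor of $G$ would split off from $\Lambda$, or be equal to $\Lambda$.

**Corollary 3.4.** *If $J\ne S$ and $w_J\in\mathcal W_\Gamma$, then $J\subset\Theta$.*

*Proof.* Let $J'$ be the union of the components of $S$ which are contained in $J$. Lemma 3.3, applied to $J$ and to $\iota(J)$, gives $J\setminus J'\subset\Theta$. Hence $w_{J'}=w_Jw_{J\setminus J'}$ belongs to $\mathcal W_\Gamma$.

If $J'\neq\emptyset$, it defines a nontrivial splitting $G=G'\times G''$. For $p=((\xi',\xi''),(\zeta',\zeta''))\in\Lambda^{(2)}$ we then have $(\zeta',\xi'')=p_{w_{J'}}\in\Lambda$. Since $\Lambda^{(2)}$ is dense in $\Lambda\times\Lambda$, this makes $\Lambda$ a product, a contradiction. ∎

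**Theorem 3.5.** $\ \mathcal W_\Gamma=\mathcal W_\Theta\cup\mathcal W_\Theta w_0$.

*Proof.* As $w_0\in\mathcal W_\Gamma\setminus\mathcal W_\Theta$, we can choose an element $u\in\mathcal W_\Gamma\setminus\mathcal W_\Theta$ of minimal length. Put $J:=\{s\in S\mid s\le u\}$.

The Demazure powers of $u$ lie in $\mathcal W_J$ and increase. They stabilize at an element $y$ with $y*s\le y*u=y$ for all $s\in J$, that is, at $y=w_J$. By Lemma 3.2 we have $w_J\in\mathcal W_\Gamma$. Since $u\notin\mathcal W_\Theta$, Corollary 3.4 forces $J=S$. Thus
$$s\le u^{-1}\quad\text{for all }s\in S.\tag{6}$$

Write $u*u^{-1}=u'u^{-1}$ with $u'\le u$. Then $u'\in\mathcal W_\Gamma$ by Lemma 3.2, and $u'\ne u$ because $u*u^{-1}\ne1$. By minimality, $u'\in\mathcal W_\Theta$. If $z$ denotes the longest element of $\mathcal W_\Theta u^{-1}$, we get
$$u\le u*u^{-1}\le z.\tag{7}$$

By the subword property, every $x\le z$ has the form $x=x'x''$ with $x'\in\mathcal W_\Theta$ and $x''\le u^{-1}$. If $x\in\mathcal W_\Gamma$, then $x''\in\mathcal W_\Gamma$, so either $x''\in\mathcal W_\Theta$ or $x''=u^{-1}$. Hence
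$$\{x\in\mathcal W_\Gamma\mid x\le z\}\subset\mathcal W_\Theta\cup\mathcal W_\Theta z.\tag{8}$$

In particular $u\in\mathcal W_\Theta z$, so that $z=w_\Theta*u$. For every $s\in S$, (6) and (7) now give
$$z*s=w_\Theta*u*s\le w_\Theta*u*u^{-1}\le w_\Theta*z=z.$$
Therefore $z=w_0$, and the theorem follows from (8). ∎

## 4 Returns of flats

We keep the assumptions of section 3. Put
$$\mathcal C_\Theta:=\bigcup_{w\in\mathcal W_\Theta}w\,\mathfrak a^+ .$$
Let $\varphi$ be the sum of the fundamental weights belonging to $S\setminus\Theta$. This linear form is $\mathcal W_\Theta$-invariant. Every component of $S$ meets $S\setminus\Theta$, so $\varphi$ is a combination of all simple roots with positive coefficients. After rescaling $\varphi$ we therefore have
$$\varphi(v)\ge\|v\|\quad\text{for all }v\in\mathcal C_\Theta.$$

**Theorem 4.1.** *Suppose $p^0$ is generic and is the fixed pair of some $h\in\Gamma$. Then there exist a compact neighborhood $C$ of the identity in $G$ and $R>0$ with the following property. If $v\in\mathfrak a$ and*
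$$\Gamma\cap C\,Me^v\,C^{-1}\ne\emptyset,$$
*then $\|v\|\le R$ or $v\in\pm\mathcal C_\Theta$. In particular $\|v\|\le R+|\varphi(v)|$.*

*Proof.* Otherwise there are elements $g_n=c_nm_ne^{v_n}d_n^{-1}$ of $\Gamma$ with
$$c_n,d_n\to\mathrm{id},\qquad m_n\in M,\qquad\|v_n\|\to\infty,\qquad v_n\notin\pm\mathcal C_\Theta.$$
Pass to a subsequence along which $m_n$ converges, $v_n=wy_n$ for a fixed $w\in\mathcal W$ and $y_n\in\mathfrak a^+$, and $\alpha(y_n)$ converges in $[0,\infty]$ for every $\alpha\in S$. Let $J$ be the set of $\alpha\in S$ for which the limit is finite. Then $J\ne S$.

The maps $\operatorname{Ad}(e^{y_n})$ on $\mathfrak n^-$ converge to a linear map. Its image is the sum of the negative root spaces for the roots spanned by $J$. Hence on the open cell $wN^-B/B$ the maps $g_n$ converge locally uniformly to a regular map, whose image is a Zariski dense subset of the residue $\mathcal R:=wQ_J/B$. As $\Lambda$ is closed, invariant and Zariski dense, it follows that $\Lambda\cap\mathcal R$ is Zariski dense in $\mathcal R$.

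Let $w'$ and $w''=w'w_J$ be the shortest and the longest element of $w\mathcal W_J$. The residue $\mathcal R$ is covered by the cells $N^+xB/B$ with $x\in w\mathcal W_J$, and also by the cells $N^-xB/B$ with $x\in w\mathcal W_J$. Its intersections with $N^+w''B/B$ and with $N^-w'B/B$ are therefore nonempty and Zariski open in $\mathcal R$, so both meet $\Lambda$. Applying (3) to $h$, we see that $w'B$ and $w''B$ lie in $\Lambda$. Since $p^0$ is generic,
$$w',\ w''\in\mathcal V.$$

Now apply the same argument to $g_n^{-1}$. We have $-v_n\in ww_0\mathfrak a^+$, and $J$ is replaced by $\iota(J)$. The relevant coset is $ww_0\mathcal W_{\iota(J)}=w\mathcal W_Jw_0$, and its extreme elements are $w'w_0$ and $w''w_0$. So these belong to $\mathcal V$ as well.

By (4), $w'$ and $w''$ lie in $\mathcal W_\Gamma$, and hence so does $w_J$. Corollary 3.4 gives $J\subset\Theta$, so that $w\in w'\mathcal W_J\subset\mathcal W_\Gamma$. By Theorem 3.5, $v_n\in w\mathfrak a^+\subset\pm\mathcal C_\Theta$, a contradiction. ∎

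**Corollary 4.2.** *In the situation of Theorem 4.1 there exists $b>0$ with the following property. For all $q\in\mathcal F^{(2)}$ and $t\ge0$, at most $b(1+t)$ regular axial elements of $\Gamma$ have translation length $\le t$ and fixed pair in $\Gamma q\cap Cp^0$.*

*Proof.* We may assume that $q=c_0p^0$, with $c_0\in C$, is the fixed pair of one such element $\gamma_0$. For each pair in $\Gamma q\cap Cp^0$ choose $c\in C$ which maps $p^0$ to it, taking $c_0$ for $q$. Every element of
$$\mathcal G:=\{g\in\Gamma\mid gq\in Cp^0\}$$
then lies in $cMe^{v(g)}c_0^{-1}$ for a unique $v(g)\in\mathfrak a$, where $c$ is the element chosen for $gq$.

Put $f(g):=\varphi(v(g))$, and let $Z$ be the stabilizer of $q$ in $\Gamma$. Then $f(gz)=f(g)+f(z)$ for $g\in\mathcal G$ and $z\in Z$.

For $g,g'\in\mathcal G$ we have $gg'^{-1}\in CMe^{v(g)-v(g')}C^{-1}$. If $|f(g)-f(g')|\le1$, Theorem 4.1 places $gg'^{-1}$ in a compact set which does not depend on $q$. By discreteness there is a number $n_0$, independent of $q$, such that $f$ maps at most $n_0$ elements of $\mathcal G$ into any interval of length $1$.

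It follows that $f(Z)=\theta\mathbb Z$, where $0<\theta\le f(\gamma_0)\le\|\varphi\|t$. Put $\theta':=\max\{1,\theta\}$. Each coset in $\mathcal G/Z$ has a representative with $0\le f<\theta$. Hence
$$\#(\Gamma q\cap Cp^0)\le n_0(1+\theta)\le2n_0\theta'.$$

An element to be counted whose fixed pair is $gq$ has the form $gzg^{-1}$, with $z\in Z$ and $0<f(z)\le\|\varphi\|t$. There are at most $n_0(1+\|\varphi\|t/\theta')$ such $z$. The total is therefore at most
$$2n_0^2\,(\theta'+\|\varphi\|t)\le2n_0^2\,(1+2\|\varphi\|t).\qquad∎$$

The proof also shows that $Z$ is virtually cyclic. Thus every regular axial element of $\Gamma$ with fixed pair in $Cp^0$ has a virtually cyclic centralizer.

## 5 Growth of conjugacy classes

We return to a general group $\Gamma$ satisfying $(*)$, and let $W$ be as in Theorem 1. Choose a splitting $G=G_1\times\dots\times G_n$ with $\Lambda=\Lambda_1\times\dots\times\Lambda_n$ and with $n$ maximal. Each $\Lambda_k$ is indecomposable, and it is the limit set of the projection $\Gamma_k$ of $\Gamma$ to $G_k$.

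A simple factor of $G$ which preserves $\Lambda$ splits off its full Furstenberg boundary. Hence $G_0$ is the product of those $G_k$ for which $\Lambda_k$ is full. We number the remaining factors $G_1,\dots,G_m$. By $(*)$, the map $\Gamma\to\Gamma_1\times\dots\times\Gamma_m$ is injective.

For $k\le m$ the group $\Gamma_k$ is discrete. Indeed, by Zariski density the Lie algebra of its closure is an ideal, and the corresponding factors of $G_k$ preserve $\Lambda_k$. So sections 3 and 4 apply to $\Gamma_1,\dots,\Gamma_m$.

The pairs in $\Lambda^{(2)}$ whose flat meets $W$ form a nonempty open set. The pairs whose first $m$ components are generic form an open dense set. Choose a regular axial $h\in\Gamma$ whose fixed pair lies in both.

The statements of Theorems 1 and 2 do not depend on the base point. We may thus assume that $o\in W\cap\operatorname{Ax}(h)$ and that the fixed pair of $h$ is $p^0$. Choose a compact neighborhood $C$ of the identity with $Co\subset W$, so small that its projections to $G_1,\dots,G_m$ satisfy Theorem 4.1. Put $O:=Cp^0$. The flat of any pair in $O$ then meets $W$.

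**Proposition 5.1.** *There exists $b>0$ such that for every maximal flat $F$ and every $t\ge0$, at most $b(1+t)^m$ regular axial $\gamma\in\Gamma$ satisfy*
$$(\gamma^+,\gamma^-)\in O,\qquad\|\lambda(\gamma)\|\le t,\qquad\operatorname{Ax}(\gamma)\in\Gamma F.$$

*Proof.* The fixed pair of such a $\gamma$ lies in $\Gamma q$, where $q$ is one of the $\#\mathcal W$ pairs of opposite chambers of $F$. For each $q$ and each $k\le m$, Corollary 4.2 leaves at most a constant times $1+t$ possibilities for the projection of $\gamma$ to $\Gamma_k$. These projections determine $\gamma$. ∎

We need the following results of Quint [Q1], which hold for all Zariski dense discrete groups.

- **(Q1)** The limit $\lim_{t\to\infty}\frac1t\log N_\Gamma(t)$ exists and equals $\delta(\Gamma)$.
- **(Q2)** The homogeneous extension of $\psi_\Gamma$ is finite and concave on $\mathcal L$, and positive in its interior. In particular it is continuous in the interior of $\mathcal L$.
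- **(Q3)** Put $\nu_\rho(x):=\#\{\gamma\in\Gamma\mid\|\mu(\gamma)-x\|\le\rho\}$. There exist $\rho,\rho',c'>0$ such that $\nu_{\rho'}(x+y)\ge c'\,\nu_\rho(x)\,\nu_\rho(y)$ for all $x,y\in\mathfrak a$.

*Proof of Theorem 1.* Regular axial elements whose flats lie in different $\Gamma$-orbits are not conjugate, so $P_{reg}(t;W)\le P(t;W)$. By (2), every class counted by $P(t;W)$ contains an element $\gamma$ with $d(o,\gamma o)\le t+2\operatorname{diam}W$. This gives the upper bound.

For the lower bound, consider the map $g\mapsto\hat g$ of Lemma 2.3. Its fibers have at most $(\#\Phi)^2$ elements. For large $b$, it sends every $g$ with $d(o,go)\le t-b$ to a regular axial element of translation length $\le t$ with fixed pair in $O$. The flat of this element meets $W$. By Proposition 5.1,
$$N_\Gamma(t-b)\le(\#\Phi)^2\,b\,(1+t)^m\,P_{reg}(t;W).$$
Enlarging $b$ gives the asserted inequality, and the limits follow from (Q1). ∎

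## 6 Growth in prescribed directions

We keep the notation of section 5. Proposition 5.1 has the following consequence.

**Lemma 6.1.** *Let $E,E'\subset\mathfrak a$, and let $\Phi\subset\Gamma$ be finite. Suppose that for all but finitely many $g\in\Gamma$ with $\mu(g)\in E'$, the set $\Phi g\Phi$ contains a regular axial element with fixed pair in $O$ and Jordan projection in $E$. Then $\tau(E')\le\tau_W(E)$.*

*Proof.* Assign to $g$ the conjugacy class of such an element $\gamma$. By (1) and (2), $\|\lambda(\gamma)-\mu(g)\|$ is bounded. By Proposition 5.1, the number of $g$ assigned to $[\gamma]$ is at most a constant times $(1+\|\lambda(\gamma)\|)^m$. Polynomial factors do not affect exponents of convergence. ∎

The next two lemmata do not use $(*)$. In both, $v$ is a unit vector in the interior of $\mathcal L$, and $\pi:\mathfrak a\to v^\perp$ is the orthogonal projection.

**Lemma 6.2.** *If $0<s<\psi_\Gamma(v)$, there is a tube $T'$ of direction $v$ with $\tau(T')\ge s$.*

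*Proof.* This is trivial in rank one, so assume $v^\perp\neq0$. Put $\nu:=\nu_\rho$. Covering a ball of radius $\rho'$ by balls of radius $\rho$, we deduce from (Q3) that there are $c,r>0$ with the following property. For all $x,y\in\mathfrak a$ there exists $z$ such that
$$\|z-x-y\|\le r,\qquad\nu(z)\ge c\,\nu(x)\,\nu(y).\tag{9}$$

Fix $s'\in(s,\psi_\Gamma(v))$. By (Q2) we can choose finitely many unit vectors $v_i$ near $v$ with $\psi_\Gamma(v_i)>s'$, such that the convex hull of the $\pi(v_i)$ is a neighborhood of $0$ in $v^\perp$. By the definition of $\psi_\Gamma$, there are arbitrarily long vectors $y_i$, with direction arbitrarily close to $v_i$, such that $\nu(y_i)\ge e^{s'\|y_i\|}$. We fix them so that:

- $c\,\nu(y_i)\ge e^{s(\|y_i\|+r)}$ and $\langle y_i,v\rangle\ge r+1$ for all $i$;
- for every $x\in v^\perp$ there is an $i$ with $\langle x,y_i\rangle\le-(r+1)\|x\|$.

Put $z_0=0$. Given $z_n$, choose $i$ for $x=\pi(z_n)$ as in the second condition, and let $z_{n+1}$ be obtained from $z_n$ and $y_i$ by (9). Then
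$$\|\pi(z_{n+1})\|^2\le\|\pi(z_n)\|^2-2\|\pi(z_n)\|+\max_i(\|y_i\|+r)^2 ,$$
so $\pi(z_n)$ is bounded. Moreover $\langle z_n,v\rangle\ge n$, and $\nu(z_n)\ge e^{s\|z_n\|}$ by induction. Any tube which contains the closed $\rho$-balls around all $z_n$ has the required property. ∎

To pass from wide tubes to narrow ones we use the density of the group generated by the Jordan projections, as Dang and Glorieux do in their proof of topological mixing [DG].

**Lemma 6.3.** *For any two tubes $T,T'$ of direction $v$, the hypothesis of Lemma 6.1 holds for $E=T$, $E'=T'$ and some finite set $\Phi$.*

*Proof.* Let $(g_n)$ be any sequence of distinct elements of $\Gamma$ with $\mu(g_n)\in T'$. It suffices to find $f,f'\in\Gamma$ such that, for infinitely many $n$, the element $fg_nf'$ is regular axial with fixed pair in $O$ and Jordan projection in $T$. Indeed, if the lemma failed, an exhaustion of $\Gamma$ by finite sets would produce a sequence without this property.

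Write $g_n=k_ne^{\mu_n}k_n'$ with $k_n,k_n'\in K$ and $\mu_n=\mu(g_n)$. We may assume that $k_n\to k$, $k_n'\to k'$ and $\pi(\mu_n)\to y$. Since $v$ lies in the interior of $\mathfrak a^+$, we have $\alpha(\mu_n)\to\infty$ for all $\alpha\in S$. Choose $y_0\in v^\perp$ and $\eta>0$ such that $\pi(T)$ contains the ball of radius $4\eta$ around $y_0$.

By Lemma 2.3, every direction of $\mathcal L$ is a limit of directions of Jordan projections of regular axial elements of $\Gamma$. Together with Benoist's density theorem, this allows us to choose regular axial $\gamma_1,\dots,\gamma_j\in\Gamma$ such that the vectors $u_i:=\pi(\lambda(\gamma_i))$ generate an $\eta$-dense subgroup of $v^\perp$ and span $v^\perp$ as a convex cone.

In particular $\sum t_iu_i=0$ for some $t_i>0$. By Dirichlet's approximation theorem, there are arbitrarily small sums $\sum n_iu_i$ in which all integers $n_i$ are arbitrarily large. Hence for every $n_0$ the set
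$$\Big\{\sum n_iu_i\ \Big|\ n_i\in\mathbb N,\ n_i\ge n_0\Big\}\quad\text{is }2\eta\text{-dense in }v^\perp.\tag{10}$$

Choose $b_i\in G$ with $b_i^{-1}\gamma_ib_i\in Me^{\lambda(\gamma_i)}$. By Zariski density there are $f_0,\dots,f_{j+1}\in\Gamma$ such that the elements
$$x_0=f_0b_1,\qquad x_i=b_i^{-1}f_ib_{i+1}\ \ (0<i<j),\qquad x_j=b_j^{-1}f_jk,\qquad x_{j+1}=k'f_{j+1}$$
all lie in $N^-MAN^+$. Consider
$$f=h^{n_0}f_0\,\gamma_1^{n_1}f_1\cdots\gamma_j^{n_j}f_j,\qquad f'=f_{j+1}h^{n_0}.$$

Suppose $n_0$ is large enough and $n_i\geq n_0$ for all $i$. Then the second part of Lemma 2.1 applies to $fg_nf'$ for all large $n$. This element is therefore regular axial with fixed pair in $O$. For large $n$, the vector $\pi(\lambda(fg_nf'))$ lies within $2\eta$ of
$$2n_0\,\pi(\lambda(h))+\sum_{i=1}^{j} n_iu_i+y+\sum_{i=0}^{j+1}\pi(a(x_i)).$$
By (10) we can choose $n_1,\dots,n_j$ so that this last vector lies within $2\eta$ of $y_0$. Then $\lambda(fg_nf')\in T$ for all large $n$. ∎

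*Proof of Theorem 2.* Let $\mathcal C\ni v$ be an open cone, and choose an open cone $\mathcal C'\ni v$ with $\overline{\mathcal C'}\setminus\{0\}\subset\mathcal C$. Outside a bounded set, any fixed metric neighborhood of $\mathcal C'$ is contained in $\mathcal C$. Hence (2) gives $\tau_W(\mathcal C')\le\tau(\mathcal C)$, while Lemmata 2.3 and 6.1 give $\tau(\mathcal C')\le\tau_W(\mathcal C)$. Taking infima proves the first assertion.

Now let $v$ lie in the interior of $\mathcal L$, and let $T$ be a tube of direction $v$. Outside a bounded set, $T\cap\mathfrak a^+$ is contained in any given open cone around $v$. So $\tau_W(T)\le\psi_\Gamma(v)$ by the first assertion. Conversely, if $0<s<\psi_\Gamma(v)$, then Lemmata 6.1, 6.2 and 6.3 give $\tau_W(T)\ge\tau(T')\ge s$. ∎
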